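\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{CP}}
\newcommand{\TT}{\mathscr{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\pr}{pr}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{problem}[lemma]{Problem}

\begin{document}

\title{Extremal Tropical Currents and Demailly's Approximation Problem on Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
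\maketitle

\begin{abstract}
We give necessary and sufficient conditions for the extremality of the current attached to a tropical cycle which need not be rational, polyhedral or locally finite. We then decide in which dimensions all strongly positive closed currents on $\PP^n$, or on any smooth projective toric variety, are limits of effective cycles. For $1\le p\le n-1$, this holds in bidimension $(p,p)$ exactly when $p=1$ or $p=n-1$; the last case is due to Demailly. For $2\le p\le n-2$ we exhibit strongly extremal tropical currents whose non-approximability is a local property, and it follows that Demailly's conjecture fails in these dimensions on every projective manifold. Finally, the case $p=1$ fails on a blow-up of $\PP^3$.
\end{abstract}

\section{Introduction}

A closed positive current is extremal if it is not a sum of two closed positive currents other than its own multiples. Integration currents along irreducible analytic sets are extremal \cite{Lelong}. Demailly \cite{DemEx} showed that they are not the only ones, and asked whether the others are at least limits of them. On a projective manifold this became the following conjecture, which implies the Hodge conjecture.
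\begin{quote}
$(\mathrm{HC}^+_p)$ Every strongly positive closed current of bidimension $(p,p)$, whose class is a real combination of integral Hodge classes, is a weak limit of effective cycles with real coefficients.
\end{quote}
Demailly proved it in codimension one.

Babaee \cite{Bab} attached a current on $(\CC^*)^n$ to each tropical $p$-cycle in $\RR^n$. His main theorem \cite[Theorem 4.8]{Bab} says that this current is strongly extremal if the cycle is connected in codimension one and has exactly $n-p+2$ cells, in sub-independent position, around each facet. Babaee and Huh \cite[Theorem 2.12]{BH} treated all locally finite rational complexes lying in no affine hyperplane: the current is strongly extremal if and only if the balanced weighting is unique up to a scalar. The latter condition is studied in \cite{BDM}. Babaee and Huh also disproved $(\mathrm{HC}^+_2)$ on a certain toric fourfold, and Adiprasito and Babaee \cite{AB} found such toric varieties for all $2\le p\le n-2$. These obstructions are cohomological, and they use a compactification adapted to the tropical cycle. To our knowledge, the spaces $\PP^n$, $\CC^n$ and $(\CC^*)^n$ considered in \cite{Bab} have remained undecided in this range, and so has the case $p=1$.

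\vskip 2mm
We first remove the polyhedral and rationality hypotheses from the extremality theorem, which also addresses the question on infinite cycles in \cite[Problem 6.8]{Bab}. A cycle will be a balanced measure carrying a measurable field of $p$-planes. The current of an effective cycle is extremal \textbf{if and only if} the cycle is indecomposable and lies in no hyperplane with an integral normal vector. A parallel criterion describes strong extremality when the support has locally finite $p$-dimensional measure (Theorem \ref{extremal}).

\vskip 2mm
We then turn to approximations. For $2\le p\le n-2$, a fan with thirteen rays yields a strongly extremal current which is not a limit of effective analytic cycles, and the obstruction is local (Theorem \ref{nonapprox}). As a result, $(\mathrm{HC}^+_p)$ fails in this range on $\PP^n$, and in fact on \textbf{every} projective manifold of dimension $n$ (Corollary \ref{everyX}).

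For $p=1$ the answer is the opposite. Every closed positive current of bidimension $(1,1)$ on a smooth projective toric variety is a limit of effective cycles (Theorem \ref{curves}). On $\PP^n$, $\CC^n$ and $(\CC^*)^n$, $n\ge3$, it is a limit of multiples of irreducible algebraic curves (Corollary \ref{affine}). The approximation results of \cite[Theorem 6.4]{Bab} and \cite{Dyn} apply to tropical currents which are already known to come from algebraic varieties; we need no hypothesis on the current. Thus, for $1\le p\le n-1$ and any smooth projective toric variety of dimension $n$,
$$
(\mathrm{HC}^+_p)\ \text{holds}\quad\Longleftrightarrow\quad p=1\ \text{ or }\ p=n-1 .
$$
The case $p=1$ does not extend to all projective manifolds, or even to all rational threefolds (Proposition \ref{threefold}).

\vskip 2mm
Section 2 collects the results which we quote. Section 3 introduces the cycles, and Section 4 proves the extremality theorem. Section 5 contains the local obstruction. Section 6 deals with curves, and closes with two problems.

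\section{Currents}

We follow \cite{Dembook}, with $dd^c=\frac{i}{2\pi}\partial\db$. On a complex manifold $X$, let $PC^p(X)$ and $SPC^p(X)$ be the cones of closed currents of bidimension $(p,p)$ which are positive, respectively strongly positive. They are metrizable in the weak topology, and they coincide for $p=1$. Put
$$
\cI^p(X)=\{\lambda[Z]:\ \lambda\ge0,\ Z\subset X\text{ irreducible analytic of dimension }p\},
$$
and let $\cA^p(X)$ be the closed convex cone generated by $\cI^p(X)$.

\begin{definition}
A closed current $T$ of order zero is \textbf{strongly extremal} if every closed current of order zero, with the same bidimension and support, is a multiple of $T$.
\end{definition}

It is equivalent to test all $S$ with support contained in that of $T$. Indeed, $T+cS$ then has the same support as $T$ for all but countably many $c$.

\subsection{Support and approximation theorems}

We write $\HH^p$ for Hausdorff measure and $\mathbf M$ for mass.

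\begin{theorem}[Skoda--El Mir; {\cite[III.2]{Dembook}}]\label{SEM}
A closed positive current on the complement of an analytic set $Y\subset X$, with finite mass near each point of $Y$, has a closed extension by zero. If $Y$ is smooth and $T\in PC^p(X)$, then $\mathbf 1_YT$ is the direct image of an element of $PC^p(Y)$.
\end{theorem}

\begin{theorem}[\cite{White}]\label{rect}
A locally normal $p$-current in $\RR^n$, whose support has locally finite $\HH^p$-measure, has the form $f\xi\,\HH^p|_M$. Here $M$ is countably $p$-rectifiable, $\xi$ is a unit $p$-vector orienting its tangent plane, and $f$ is a function.
\end{theorem}

\begin{theorem}[{\cite[4.2.24]{Federer}}]\label{Fed}
Let $T$ be a compactly supported normal current in $\RR^N$. There are real polyhedral chains $P_k\to T$, with supports in arbitrarily small neighbourhoods of the support of $T$, such that
$$\mathbf M(P_k)+\mathbf M(\partial P_k)\le \mathbf M(T)+\mathbf M(\partial T)+1/k .$$
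\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{SZ}}; see also \cite{DemEx}]\label{SZ}
Let $\Omega$ be a K\"ahler form with rational class on a compact complex surface. As $N\to\infty$ through sufficiently divisible integers, there are curves $C_N$ of class $N\{\Omega\}$ with $N^{-1}[C_N]\to\Omega$.
\end{theorem}

By Bertini's theorem, a small perturbation makes these curves smooth and connected.

\section{Tropical cycles}

Let $1\le p\le n-1$. Components of $p$-vectors are indexed by $p$-tuples $I,J$ and are alternating in the entries. The symbol $I'$ stands for a $(p-1)$-tuple.

\begin{definition}\label{cycle}
Let $\mu$ be a complex Radon measure on $\RR^n$ and $x\mapsto H_x$ a Borel field of real $p$-planes. Let $\xi(x)$ be a unit $p$-vector spanning $H_x$; its sign plays no role. The matrix of measures $V=\xi\otimes\xi\,\mu$ is a \textbf{measurable tropical $p$-cycle}, or simply a \textbf{cycle}, if
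\begin{equation}\label{bal}
\sum_j\partial_{x_j}V^{jI',J}=0\qquad\text{for all }I',J .
\end{equation}
Its support is denoted by $|V|$. It is \textbf{effective} if $\mu\ge0$. It is \textbf{indecomposable} if every bounded Borel function $f$ for which $fV$ is a cycle is constant $\mu$-almost everywhere. It is \textbf{resonant} if $\langle m,x\rangle$ is constant on $|V|$ for some $m\in\ZZ^n\setminus\{0\}$.
\end{definition}

These cycles are special supercurrents in the sense of Lagerberg \cite{Lag}; see \cite{BGJK} for the relation between supercurrents and complex currents.

\begin{example}\label{poly}
Take a locally finite polyhedral complex of dimension $p$, with arbitrary real slopes, and let $V=\sum_\sigma c_\sigma\,\xi_\sigma\otimes\xi_\sigma\,\HH^p|_\sigma$. If $\tau$ is a facet of the cell $\sigma$, let $\nu_{\sigma/\tau}$ be the inward unit normal. The left side of \eqref{bal} is
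$$
\sum_\tau\xi_\tau\otimes\Big(\sum_{\sigma\supset\tau}c_\sigma\nu_{\sigma/\tau}\wedge\xi_\tau\Big)\HH^{p-1}|_\tau .
$$
So \eqref{bal} is the balancing condition $\sum_{\sigma\supset\tau} c_\sigma\nu_{\sigma/\tau}=0$. A rational tropical cycle with weights $m_\sigma$ corresponds to $c_\sigma=(2\pi)^pm_\sigma\,\mathrm{covol}(H_\sigma\cap\ZZ^n)$.

Every cycle supported by the complex has the above form. Its columns are closed $p$-currents, so Theorem \ref{rect} gives this form with a function $c_\sigma$ on each cell, and \eqref{bal} makes that function constant.
\end{example}

\begin{lemma}\label{leibniz}
Let $V$ be a cycle and $m\in\RR^n$. If $m\perp H_x$ almost everywhere, then $\arctan(\langle m,x\rangle)V$ is a cycle. If $\langle m,x\rangle$ is constant on $|V|$, then $m\perp H_x$ almost everywhere.
\end{lemma}

\begin{proof}
For smooth $g$, the left side of \eqref{bal} for $g(\langle m,x\rangle)V$ equals $g'(\langle m,x\rangle)\sum_jm_jV^{jI',J}$. These sums all vanish exactly when $m\perp H_x$ almost everywhere. Take $g=\arctan$ for the first claim and $g(t)=t$ for the second.
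\end{proof}

\section{Tropical currents}

On $(\CC^*)^n$ write $w=\log z=x+i\theta$, so that $x=\Log z$. We use the Euclidean metric in $w$, and $d\theta$ is the Haar probability measure. If $\varphi$ is a $(p,p)$-form, let $\varphi(H)$ be the ratio of its restriction to $H\oplus iH$ and the volume form of that plane. For a cycle $V$ we set
$$
\langle\TT(V),\varphi\rangle=\iint\varphi_{x+i\theta}(H_x)\,d\theta\,d\mu(x).
$$
This current is strongly positive when $V$ is effective. For rational polyhedral cycles, Fubini's theorem shows that it is the tropical current of \cite{Bab,BH}.

\begin{theorem}\label{extremal}
Let $V\neq0$ be a measurable tropical $p$-cycle. Then $\TT(V)$ is closed, and the following hold.
\begin{enumerate}
\item[(a)] Suppose that $V$ is effective. Then $\TT(V)$ is extremal in $PC^p$, or equivalently in $SPC^p$, if and only if $V$ is indecomposable and not resonant.
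\item[(b)] Suppose that $|V|$ has locally finite $\HH^p$-measure. Then $\TT(V)$ is strongly extremal if and only if $V$ is not resonant and every cycle supported by $|V|$ is a multiple of $V$.
\end{enumerate}
\end{theorem}

The affine hull of a rational complex is parallel to a rational subspace. Such a complex is therefore resonant exactly when it lies in a hyperplane, and (b) contains the theorems of \cite{Bab,BH}. As in those papers, the proof uses Fourier series.

For a current $S$ of order zero and bidimension $(p,p)$, define measures by $S^{IJ}(f)=\langle S,\,2^{-p}i^{p^2}f\,dw_I\wedge d\bar w_J\rangle$. For $m\in\ZZ^n$, put
$$S_m^{IJ}=\Log_*\big(e^{-i\langle m,\theta\rangle}S^{IJ}\big).$$
The matrices $S_m$ determine $S$. For $S=\TT(V)$, we have $S_0=V$ and $S_m=0$ for $m\ne0$.

\begin{lemma}\label{fourier}
The current $S$ is closed if and only if, for all $m,I',J$,
\begin{equation}\label{modes}
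\sum_j(\partial_{x_j}+m_j)S_m^{jI',J}=0,\qquad \sum_j(\partial_{x_j}-m_j)S_m^{J,jI'}=0 .
\end{equation}
If $S_m=\xi\otimes\xi\,\mu_m$ as in Definition \ref{cycle}, then \eqref{modes} says that $S_m$ is a cycle whose planes are almost everywhere orthogonal to $m$.
\end{lemma}

\begin{proof}
The equations $\partial S=\db S=0$ read $\sum_j\partial_{w_j}S^{jI',J}=0$ and $\sum_j\partial_{\bar w_j}S^{J,jI'}=0$. Testing them on the functions $g(x)e^{-i\langle m,\theta\rangle}$ gives \eqref{modes}. When $S_m$ is symmetric, add and subtract the two equations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extremal}]
Closedness follows from Lemma \ref{fourier}.

\textbf{Step 1: necessity.} If $V$ is resonant for $m$, then $\cos\langle m,\theta\rangle\,\TT(V)$ is closed by Lemmas \ref{leibniz} and \ref{fourier}. This contradicts strong extremality. In case (a), the currents $(1\pm\cos\langle m,\theta\rangle)\TT(V)$ also contradict extremality in $SPC^p$. If $fV$ is a cycle with $f$ bounded and not constant, we may assume that $f$ is real with $|f|\le1$, and use $\TT((1\pm f)V)$ in the same way. In case (b), a second cycle $V'$ on $|V|$ gives a second closed current $\TT(V')$.

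\textbf{Step 2: sufficiency in (a).} Let $S$ and $\TT(V)-S$ be closed and positive. The density of $S$ with respect to $\mu\otimes d\theta$ is a Hermitian form $h$ on $p$-covectors, with $0\le h(\beta,\beta)\le|\beta(\xi)|^2$ for decomposable $\beta$.

Let $\ell$ be a linear form vanishing on $H_x$, and $\gamma$ a decomposable $(p-1)$-covector. The form $(\ell_1,\ell_2)\mapsto h(\ell_1\wedge\gamma,\ell_2\wedge\gamma)$ is semipositive and vanishes at $(\ell,\ell)$. Hence $h(\ell\wedge\gamma,\ell'\wedge\gamma)=0$ for every $\ell'$. The tensors $\gamma\otimes\bar\gamma$ span all $(p-1,p-1)$-covectors, so $h(\ell\wedge\gamma,\cdot)=0$. Thus $h$ is a multiple of $\xi\otimes\xi$, and $S=f(x,\theta)\TT(V)$ with $0\le f\le1$.

Consequently $S_m=f_mV$ with $f_m$ bounded. By Lemma \ref{fourier} this is a cycle, so $f_m$ is constant. Suppose that $f_m\ne0$ for some $m\neq0$. Then $m\perp H_x$ almost everywhere. By Lemma \ref{leibniz} and indecomposability, $\langle m,x\rangle$ is constant on $|V|$, which is excluded. Hence $S=f_0\TT(V)$.

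\textbf{Step 3: sufficiency in (b).} Let $S$ be closed, of order zero, and supported by $\Log^{-1}|V|$. By \eqref{modes}, each row and each column of $S_m$ is a locally normal $p$-current supported by $|V|$. Apply Theorem \ref{rect} to their real and imaginary parts. Two rectifiable sets have the same tangent plane almost everywhere on their intersection. So all rows and columns are pointwise proportional to one simple unit $p$-vector $\xi'$, and $S_m=\xi'\otimes\xi'\,\mu_m$. By Lemma \ref{fourier} and the hypothesis, $S_m$ is a multiple of $V$. As in Step 2, it vanishes for $m\ne0$.
\end{proof}

\section{Non-approximable tropical currents in $\PP^n$}

\begin{theorem}\label{nonapprox}
Let $2\le p\le n-2$. There is an effective polyhedral $p$-cycle $V$ in $\RR^n$, with real slopes, such that $\TT(V)$ is strongly extremal and does not belong to $\cA^p((\CC^*)^n)$. Its extensions by zero to $X=\CC^n$ and $X=\PP^n$ are extremal in $SPC^p(X)$ and do not belong to $\cA^p(X)$.
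\end{theorem}

The idea of contradicting the Hodge index theorem with a fan comes from \cite{BH}. We replace that theorem by a local inequality, which rests on the integration by parts in Siu's $\partial\db$-Bochner formula \cite{Siu}. We first construct the fan, then prove the inequality.

\subsection{A fan with thirteen rays}

Let $\alpha=2\pi/13$, and consider the unit vectors
$$
v_j=2^{-1/2}(e^{ij\alpha},e^{5ij\alpha})\in\CC^2=\RR^4,\qquad j\in\ZZ/13\ZZ .
$$
Let $F$ consist of the cones $\langle v_j,v_{j+1}\rangle$ and $\langle v_j,v_{j+5}\rangle$, all with weight one. For $d\ge4$, embed $\RR^4$ isometrically in $\RR^d$, so that it lies in no rational hyperplane.

\begin{lemma}\label{fan}
The cones of $F$ form a fan, whose balanced weightings are the constant ones. Moreover, there are $\gamma\in(0,1)$ and a smooth function $\phi$ on $S^{d-1}$, not identically zero on the graph $G=|F|\cap S^{d-1}$, such that
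$$
\phi''=-\gamma^2\phi\ \text{ on each edge of }G,\qquad \int_G(\phi')^2=\gamma^2\int_G\phi^2 .
$$
Derivatives and integrals are taken with respect to arc length.
\end{lemma}

\begin{proof}
Write $(\zeta_1,\zeta_2)$ for the coordinates of $\CC^2$. The rays lie in $|\zeta_1|=|\zeta_2|$. In the interior of $\langle v_j,v_{j+1}\rangle$ we have $|\zeta_1|>|\zeta_2|$, because $\cos\alpha>\cos5\alpha$, and also $j\alpha<\arg\zeta_1<(j+1)\alpha$. Since $25\equiv-1$ modulo $13$, the isometry $(\zeta_1,\zeta_2)\mapsto(\zeta_2,\bar\zeta_1)$ maps $v_j$ to $v_{5j}$ and exchanges the two kinds of cones. Hence the open cones are pairwise disjoint. All edges of $G$ have the same length $l$, with $\cos l=\frac12(\cos\alpha+\cos5\alpha)$.

Suppose that $av_1+a'v_{-1}+bv_5+b'v_{-5}\in\RR v_0$, with real coefficients. The imaginary parts give
$$
(a-a')\sin\alpha+(b-b')\sin5\alpha=0=(a-a')\sin5\alpha-(b-b')\sin\alpha ,
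$$
so $a=a'$ and $b=b'$. The real parts then give exactly the condition $a=b$. By rotational symmetry, the four outgoing unit tangent vectors $t_1,\dots,t_4$ at any vertex satisfy $\sum t_i=0$, and no other linear relation. As $G$ is connected, the claim on weightings follows.

Next, since $0<3\alpha<\pi/2$,
$$
\tfrac12(\cos2\alpha+\cos3\alpha)=\cos\tfrac{5\alpha}2\cos\tfrac\alpha2>\cos3\alpha\cos2\alpha=\cos l .
$$
The left side is therefore $\cos\gamma l$ for some $\gamma\in(0,1)$. Put $\phi(v_j)=\cos2j\alpha$. The sum of $\phi$ over the four neighbours of $v_j$ is $4\cos(\gamma l)\phi(v_j)$. On the edge from $v_j$ to $v_k$, set
$$
\phi(s)=\frac{\phi(v_j)\sin\gamma(l-s)+\phi(v_k)\sin\gamma s}{\sin\gamma l}.
$$
The four outgoing derivatives $b_1,\dots,b_4$ at a vertex then have sum zero. Integration by parts gives the integral identity.

The only relation among the $t_i$ is also satisfied by the $b_i$, so $b_i=\langle\eta,t_i\rangle$ for some vector $\eta$. In normal coordinates $y$ on the sphere at $v_j$, the smooth function
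$$
\phi(v_j)\cos\gamma|y|+\langle\eta,y\rangle\frac{\sin\gamma|y|}{\gamma|y|}
$$
extends $\phi$. A partition of unity gives a global extension.
\end{proof}

\subsection{An inequality on complex surfaces}

Let $W_r=\{|x|<r\}\subset(\CC^*)^d$, and let $\omega$ be the Euclidean K\"ahler form. Fix a smooth non-increasing function $\chi$ of $|x|$, equal to $1$ near $0$ and with compact support in $W_1$. Fix also a continuous function $\chi_1\ge0$ of $x$, equal to $1$ on $W_2$ and with compact support in $W_3$.

\begin{lemma}\label{bochner}
There is a constant $C$, depending only on $\chi$, with the following property. If $Z\subset W_3$ is an analytic surface, $\psi$ is a smooth real function with $|\psi|\le M$ on $W_3$, and $0<\tau\le1$, then
\begin{equation}\label{ineq}
\int_Zd\psi\wedge d^c\psi\wedge dd^c\chi+C\tau\int_Z\chi_1\,d\psi\wedge d^c\psi\wedge\omega+\frac{CM}{\tau}\int_Z\chi_1\,|dd^c\psi\wedge\omega|\ \ge\ 0 .
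\end{equation}
\end{lemma}

\begin{proof}
Resolve the singularities of $Z$ near $\overline{W_2}$ by finitely many blow-ups. The resolution carries a K\"ahler form $\omega'$ there. Let $B$ be its subset $\{|x|<r\}$, where $r\in(1,2)$ is a regular value. Each component of $B$ has non-empty boundary, since the torus contains no compact surface.

Put $\omega_\varepsilon=\omega+\varepsilon\omega'$, and solve the Dirichlet problem $dd^ch\wedge\omega_\varepsilon=0$, $h|_{\partial B}=\psi$. Write
$$
E(g)=\int_Bdg\wedge d^cg\wedge\omega_\varepsilon,\qquad Q(g)=\int_Bdg\wedge d^cg\wedge dd^c\chi .
$$
The function $f=h-\psi$ vanishes on $\partial B$, and $|f|\le2M$ by the maximum principle. Hence
$$
E(f)=\int_Bf\,dd^c\psi\wedge\omega_\varepsilon\le2M\int_B|dd^c\psi\wedge\omega_\varepsilon| .
$$
A real $(1,1)$-form of trace zero on a surface has non-positive square. Integrating by parts twice, we obtain
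$$
Q(h)=-\int_B\chi\,(dd^ch)^2\ge0 .
$$
Since $\pm dd^c\chi\le C\omega$, the Cauchy--Schwarz inequality gives
$$Q(h)\le Q(\psi)+C\tau E(\psi)+C\tau^{-1}E(f),$$
after enlarging $C$. Combine these estimates and let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonapprox}]
\textbf{Step 1: $\TT(F)$ is not in $\cA^2(W_3)$.} Suppose that effective cycles $Z_k$ converge to $\TT(F)$ in $W_3$. The inequality \eqref{ineq} is additive in $Z$, so it holds for $Z_k$. Its first two terms pass to the limit.

For the third, lift the area measure of $Z_k$ to the product of $W_3$ and the Grassmannian, by means of the tangent plane. Take a weak limit of a subsequence, and disintegrate it over $W_3$. At almost every point we obtain a probability measure on complex planes, whose unit bivectors $\eta$ satisfy $\int\eta\otimes\bar\eta=\xi\otimes\xi$. The right side has rank one, so this measure is the Dirac mass at $H_x\oplus iH_x$. The third integrand is a continuous function of the point and the plane, so it also passes to the limit.

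Thus \eqref{ineq} holds for $\TT(F)$. For a function $\psi$ of $x$, its last two integrals are constant multiples of $\int_F\chi_1|\nabla_F\psi|^2$ and $\int_F\chi_1|\Delta_F\psi|$, where the derivatives are taken inside each cone.

Let $\Psi(x)=|x|^\gamma\phi(x/|x|)$, which is harmonic on each cone. Put $\psi_\varepsilon(x)=(1-\chi(x/\varepsilon))\Psi(x)$. These smooth functions are uniformly bounded on $W_3$. By homogeneity,
$$
\int_F\chi_1|\nabla_F\psi_\varepsilon|^2=O(1),\qquad\int_F\chi_1|\Delta_F\psi_\varepsilon|=O(\varepsilon^\gamma).
$$
For small $\varepsilon$, the first term of \eqref{ineq} does not depend on $\varepsilon$. In polar coordinates $(r,s)$ on the cones, it is a positive multiple of
\begin{align*}
\int_G\int_0^\infty\Big(\Psi_r^2\,\frac{\chi'}r+\frac{\Psi_s^2}{r^2}\,\chi''\Big)r\,dr\,ds
&=\gamma^2\int_G\phi^2\cdot\int_0^\infty\big(r^{2\gamma-2}\chi'+r^{2\gamma-1}\chi''\big)dr\\
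&=2\gamma^2(1-\gamma)\int_G\phi^2\cdot\int_0^\infty r^{2\gamma-2}\chi'\,dr\ <\ 0 .
\end{align*}
Taking first $\tau$ and then $\varepsilon$ small contradicts \eqref{ineq}.

\textbf{Step 2: higher dimensions.} Let $d=n-p+2$ and $V=F\times\RR^{p-2}$. This cycle is not resonant. By Lemma \ref{fan} and Example \ref{poly}, every cycle on $|V|$ is a multiple of $V$. So $\TT(V)$ is strongly extremal by Theorem \ref{extremal}.

Let $\varrho\ge0$ be a non-zero compactly supported form of top degree on $(\CC^*)^{p-2}$. The continuous linear map $S\mapsto(\pr_1)_*(S\wedge\pr_2^*\varrho)$ sends $\TT(V)$ to a positive multiple of $\TT(F)$. By Fubini's theorem, it sends the current of a $p$-dimensional analytic set to an average of its two-dimensional fibres. It therefore maps $\cA^p$ into $\cA^2$, and Step 1 shows that $\TT(V)\notin\cA^p((\CC^*)^n)$.

\textbf{Step 3: extension.} Let $g(x)=\log(1+\sum e^{2x_j})$. The Fubini--Study mass of $\TT(V)$ over a cell $\sigma$ is a constant times $\int_\sigma\det D^2(g|_\sigma)$. This is the volume of the gradient image of $g|_\sigma$, which is bounded. Theorem \ref{SEM} gives the closed extensions. They are not approximable, since their restrictions to the torus are not. They are extremal, since a positive summand has no mass outside the torus.
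\end{proof}

\begin{corollary}\label{everyX}
Let $X$ be any projective manifold of dimension $n$, and $2\le p\le n-2$. Then $SPC^p(X)$ contains a smooth form with integral class which is not in $\cA^p(X)$.
\end{corollary}

\begin{proof}
Regularize the current of Theorem \ref{nonapprox} by convolution on $\mathrm{Aut}(\PP^n)$. As $\cA^p$ is closed, we obtain a smooth $T\in SPC^p(\PP^n)\setminus\cA^p(\PP^n)$, and we scale it to have integral class. Choose a finite morphism $f:X\to\PP^n$. If $f^*T$ were in $\cA^p(X)$, then $f_*f^*T=(\deg f)T$ would be in $\cA^p(\PP^n)$.
\end{proof}

\section{Approximations by algebraic curves}

\begin{theorem}\label{curves}
Let $X$ be a smooth projective toric variety. Then $SPC^1(X)=\cA^1(X)$. If $T\in SPC^1(X)$ has no mass outside the open torus, then $T$ is a limit of multiples of irreducible curves which meet that torus.
\end{theorem}

We first approximate $T$ by nearly holomorphic maps from Riemann surfaces. Their genus is not controlled, so we cannot expect to deform them into holomorphic maps. Instead we make them holomorphic on branched covers, one homogeneous coordinate at a time. Nearly holomorphic sections are familiar from \cite{Don}. The covers are produced by approximation in codimension one on ruled surfaces.

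\subsection{Nearly holomorphic maps}

\begin{lemma}\label{maps}
Let $(X,g,\omega)$ be a compact simply connected K\"ahler manifold, and $T\in SPC^1(X)$ with $\langle T,\omega\rangle=1$. There are compact connected Riemann surfaces $\Sigma_k$, with conformal metrics $g_k$ of total area $A_k$, and smooth maps $u_k:\Sigma_k\to X$ such that
$$
u_k^*g\le g_k,\qquad A_k^{-1}(u_k)_*[\Sigma_k]\to T .
$$
If $\nu_k=dA_k/A_k$ is the normalized area measure, then $\int|\db u_k|^2d\nu_k\to0$ and $(u_k)_*\nu_k\to T\wedge\omega$.
\end{lemma}

\begin{proof}
Embed $X$ isometrically in some $\RR^N$, and let $r$ be the nearest point retraction onto $X$. By positivity, $\mathbf M(T)\le1$. Take $P_k$ as in Theorem \ref{Fed}, with supports shrinking to $X$. A small perturbation makes their coefficients rational. Since $\langle P_k,r^*\omega\rangle\to1$, and the norm of $dr$ tends to $1$ near $X$, we have $\mathbf M(P_k)\to1$ and $\mathbf M(\partial P_k)\to0$.

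Write an integral multiple $n_kP_k$ as a sum of oriented triangles of one simplicial complex, with repetitions. Glue oppositely oriented copies of each edge in pairs, as far as possible. After composing with $r$, we obtain a Lipschitz map from a compact oriented surface to $X$. Its area is $(1+o(1))n_k$, and its boundary has length $o(n_k)$.

A loop of length $l$ in $X$ bounds a disc of area at most $Cl$. Indeed, a short loop can be coned off, and a long one can be cut into $O(l)$ loops of bounded length, which bound discs of uniformly bounded area. Cap the boundary with such discs. Join the components by cylinders mapped into paths, which have zero area. Finally, smooth the map.

We obtain $u_k:\Sigma_k\to X$ of area $(1+o(1))n_k$, with $n_k^{-1}(u_k)_*[\Sigma_k]\to T$. Let $g_k$ be $u_k^*g$ plus a sufficiently small Riemannian metric, and give $\Sigma_k$ the corresponding complex structure. Then $A_k/n_k\to1$.

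The measures $(dA_k-u_k^*\omega)/A_k$ are non-negative, and their mass tends to zero. This gives the convergence of $(u_k)_*\nu_k$. In a positive orthonormal frame $(e_1,e_2)$,
$$
|du_k(e_2)-Jdu_k(e_1)|^2dA_k=|du_k|^2dA_k-2u_k^*\omega\le2(dA_k-u_k^*\omega),
$$
which gives the estimate on $\db u_k$.
\end{proof}

\subsection{Meromorphic sections on branched covers}

Put $q_\delta(r)=\delta^2/(\delta^2+r^2)$. It is $\delta^{-1}$-Lipschitz in $r$ and increasing in $\delta$. The point of the next lemma is that its constant does not depend on the surface.

\begin{lemma}\label{covers}
Let $\Sigma$ be a compact connected Riemann surface with a conformal metric of area $A$, and let $\|\cdot\|$ be the $L^2$-norm for $\nu=dA/A$. Let $L$ be a Hermitian holomorphic line bundle on $\Sigma$ with $|c_1(L)|\le K\,dA$. Let $s$ be a smooth section of $L$ with $|s|\le K$ and $\|\db s\|\le\delta^3$, where $0<\delta\le1$.

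Then there are a connected branched cover $\pi:\Sigma'\to\Sigma$, of some degree $N$, and a meromorphic section $t\ne0$ of $\pi^*L$, with polar divisor $(t)_\infty$, such that
\begin{equation}\label{error}
\frac1N\int_{\Sigma'}\min(1,|t-\pi^*s|)\,\pi^*\nu+\frac{\deg(t)_\infty}{NA}\le C\Big(\delta+\int_\Sigma q_\delta(|s|)\,d\nu\Big).
\end{equation}
The constant $C$ depends only on $K$.
\end{lemma}

\begin{proof}
\textbf{Step 1: smoothing.} Solve $\sigma+\db^*\db\sigma=s$. The smooth section $\sigma$ minimizes $\|\sigma-s\|^2+\|\db\sigma\|^2$. Comparison with $s$ gives
\begin{equation}\label{sigma}
\|\db\sigma\|\le\delta^3,\qquad\|\db^*\db\sigma\|=\|\sigma-s\|\le\delta^3 .
\end{equation}

\textbf{Step 2: a nearly positive form.} Let $\pr:S\to\Sigma$ be the ruled surface obtained by adding a section $S_\infty$ at infinity to $L$, and let $S_0$ be the zero section. In a local holomorphic frame of squared norm $e^{-\psi}$, with fibre coordinate $\zeta$, put
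$$
U=(\zeta-\sigma,\ \delta\sigma,\ \delta^2e^{\psi/2})\in\CC^3,\qquad\Theta=dd^c\log|U|^2 .
$$
The ratio $|\zeta|^2/|U|^2$ is independent of the frame. It is the squared norm of the canonical section for a smooth metric on $\cO(S_0)$. So $\Theta$ is a smooth form on $S$ in the class of $S_0$. On each fibre it is the Fubini--Study probability measure with centre $\sigma$ and radius $\delta(|\sigma|^2+\delta^2)^{1/2}$, the latter measured in the Hermitian norm. We claim that
\begin{equation}\label{lower}
\Theta\ge-\beta\,\pr^*dA,\qquad\beta=C\big(\delta^{-4}|\db\sigma|^2+\delta^{-2}|\db^*\db\sigma|+q_\delta(|\sigma|)\big).
\end{equation}

At a given point of $\Sigma$, choose a coordinate $z$ of unit length, and a frame with $\psi=0$ and $d\psi=0$ at that point. There, $\db^*\db\sigma$ is a fixed constant times $\sigma_{z\bar z}$. Restrict $U$ to a line $(z,\zeta)=(a\tau,\zeta_0+b\tau)$. At $\tau=0$,
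\begin{gather*}
U_\tau=(b-a\sigma_z,\ \delta a\sigma_z,\ 0),\qquad U_{\bar\tau}=\bar a\sigma_{\bar z}\,(-1,\delta,0),\\
U_{\tau\bar\tau}=|a|^2\big(-\sigma_{z\bar z},\ \delta\sigma_{z\bar z},\ \tfrac12\delta^2\psi_{z\bar z}\big).
\end{gather*}
Direct differentiation gives
\begin{align*}
(\log|U|^2)_{\tau\bar\tau}={}&\frac{|U_\tau|^2|U|^2-|\langle U_\tau,U\rangle|^2}{|U|^4}+\frac{|U_{\bar\tau}|^2|U|^2-|\langle U_{\bar\tau},U\rangle|^2}{|U|^4}\\
&-2\,\mathrm{Re}\,\frac{\langle U_\tau,U\rangle\langle U_{\bar\tau},U\rangle}{|U|^4}+2\,\mathrm{Re}\,\frac{\langle U_{\tau\bar\tau},U\rangle}{|U|^2}.
\end{align*}
Put $y=|U_\tau|/|U|^2$. The first term is at least $\delta^4y^2$, because the last component of $U_\tau$ is zero. The second is non-negative, and the third is at least $-2y|U_{\bar\tau}|$. The sum of these three is therefore at least
$$-\delta^{-4}|U_{\bar\tau}|^2\ge-2\delta^{-4}|a|^2|\sigma_{\bar z}|^2 .$$
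Since $|U|^2\ge\delta^2|\sigma|^2+\delta^4$, the fourth term is at least
$$
-|a|^2\big(3\delta^{-2}|\sigma_{z\bar z}|+|\psi_{z\bar z}|\,q_\delta(|\sigma|)\big).
$$
This proves \eqref{lower} away from $S_\infty$, and hence everywhere by continuity.

\textbf{Step 3: the cover.} By \eqref{sigma} and the Lipschitz bound on $q_\delta$, the integral $\int\beta\,d\nu$ is bounded by the right side of \eqref{error}. Choose a smooth function $\beta'>\beta$ such that $\int(\beta'-\beta)d\nu\le\delta$ and $B=\int\beta'dA$ is rational. As $\Theta$ is positive on the fibres, $\Omega=\Theta+\beta'\pr^*dA$ is a K\"ahler form with rational class.

Let $\Sigma'=C_N$ be a smooth connected curve given by Theorem \ref{SZ}, with $N$ large. It meets each fibre $N$ times, and it meets $S_\infty$ exactly $NB$ times, counting multiplicities. So $\pi=\pr|_{\Sigma'}$ has degree $N$, and $t=\zeta|_{\Sigma'}$ is a non-zero meromorphic section of $\pi^*L$ with $NB$ poles. This bounds the second term of \eqref{error}.

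The function $\min(1,|\zeta-s|)$ is continuous on $S$. For a Fubini--Study measure of radius $R$ on $\CC$, the mean distance to the centre is $\pi R/2$. So, as $N\to\infty$, the first term of \eqref{error} tends to
$$
\int_S\min(1,|\zeta-s|)\,\Omega\wedge\pr^*\nu\le\int_\Sigma\big(|\sigma-s|+2\delta(|\sigma|+\delta)\big)d\nu\le C\delta .\qedhere
$$
\end{proof}

\subsection{The approximation theorem}

\begin{proof}[Proof of Theorem \ref{curves}]
Let $D_1,\dots,D_r$ be the boundary divisors, which are themselves smooth projective toric varieties. By Theorem \ref{SEM} and induction on the dimension, it suffices to treat a current $T\ne0$ with no mass on them. Choose a very ample divisor $H=\sum b_\rho D_\rho$ and a K\"ahler form $\omega\in c_1(H)$, and normalize $\langle T,\omega\rangle=1$. As $X$ is simply connected, Lemma \ref{maps} provides maps $u_k$. We usually omit the index $k$.

\textbf{Step 1: homogeneous coordinates.} Let $a_\rho\in\ZZ^n$ be the primitive generator corresponding to $D_\rho$, and $x_\rho$ the canonical section of $\cO(D_\rho)$. We have $\mathrm{div}\,z^m=\sum\langle m,a_\rho\rangle D_\rho$ for $m\in\ZZ^n$. Hence
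$$e_m=z^{-m}\prod_\rho x_\rho^{\langle m,a_\rho\rangle}$$
is a nowhere vanishing holomorphic section of $\bigotimes\cO(D_\rho)^{\langle m,a_\rho\rangle}$. Choose metrics on the $\cO(D_\rho)$ for which all $|e_m|=1$. This is possible because $n$ of the $a_\rho$ form a basis of $\ZZ^n$, so we can choose the other metrics freely and solve for these $n$. The sections $e_m$ are then parallel.

The pulled back connection makes $L_\rho=u^*\cO(D_\rho)$ a Hermitian holomorphic line bundle on the Riemann surface $\Sigma$. The pullback of $e_m$ is parallel, hence holomorphic. The curvature of $L_\rho$ and the section $s_\rho=u^*x_\rho$ are bounded independently of $k$, and $|\db s_\rho|\le C|\db u|$. So there are $\delta_k\to0$ with $\|\db s_\rho\|\le\delta_k^3$. Since $T$ has no mass on $D_\rho$,
\begin{equation}\label{small}
\lim_{\delta\to0}\lim_{k\to\infty}\int q_\delta(|s_\rho|)\,d\nu_k=\lim_{\delta\to0}\int q_\delta(|x_\rho|)\,T\wedge\omega=0 .
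\end{equation}
By monotonicity in $\delta$, the right side of \eqref{error} for $s_\rho$ and $\delta_k$ tends to zero.

Apply Lemma \ref{covers} to each $s_\rho$, and normalize the fibre product of the resulting $r$ covers. Pulling back does not change the left side of \eqref{error}. The sum of these left sides over $\rho$ is the average of the corresponding sums on the components, weighted by their degrees. So we can select one component $\pi:\Sigma'\to\Sigma$, of degree $N$, with meromorphic sections $t_\rho\neq0$ for which all the left sides of \eqref{error} tend to zero. Put $\tilde u=u\circ\pi$.

\textbf{Step 2: a holomorphic map.} The meromorphic functions $e_m^{-1}\prod t_\rho^{\langle m,a_\rho\rangle}$ are multiplicative in $m$. They are therefore the functions $z^m\circ v$ for a holomorphic map $v:\Sigma'\to X$ whose image meets the torus. Wherever the terms are defined,
$$
z^m(v)=z^m(\tilde u)\prod_\rho(t_\rho/\pi^*s_\rho)^{\langle m,a_\rho\rangle}.
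$$
By \eqref{error} and \eqref{small}, each $t_\rho/\pi^*s_\rho$ tends to $1$ in measure for $N^{-1}\pi^*\nu$. Thus, outside a set of small measure, $v$ is obtained from $\tilde u$ by the action of an element of the torus close to the identity. As $X$ is compact,
\begin{equation}\label{near}
\frac1{NA}\int_{\Sigma'}\mathrm{dist}(v,\tilde u)\,\pi^*dA\to0 .
\end{equation}

The embedding defined by $H$ is given by the monomials $z^m$ for which all $b_\rho+\langle m,a_\rho\rangle\ge0$. Its composition with $v$ is given by the meromorphic sections
$$e_m^{-1}\prod_\rho t_\rho^{\,b_\rho+\langle m,a_\rho\rangle}\qquad\text{of}\qquad\pi^*\bigotimes_\rho L_\rho^{b_\rho}.$$
This bundle has degree $\int\tilde u^*\omega$. The exponents are non-negative, so the poles of all these sections are bounded by $C\sum_\rho(t_\rho)_\infty$. Hence
\begin{equation}\label{degree}
\int_{\Sigma'}v^*\omega\le\int_{\Sigma'}\tilde u^*\omega+o(NA).
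\end{equation}

\textbf{Step 3: convergence of the derivatives.} Embed $X$ isometrically in a Euclidean space, and put $y=v-\tilde u$. Let $E(f)=\int_{\Sigma'}|df|^2$ be the Dirichlet integral. We have
$$E(v)=2\int v^*\omega,\qquad 2\int\tilde u^*\omega\le E(\tilde u)\le2NA .$$
By \eqref{degree},
\begin{equation}\label{energy}
E(y)=E(v)-E(\tilde u)-2\int\langle dy,d\tilde u\rangle\le o(NA)+2\Big|\int\langle dy,d\tilde u\rangle\Big| .
\end{equation}

Let $\lambda_i$ be the $1$-form on $X$ which sends a tangent vector $\eta$ to the $i$-th Euclidean coordinate of $J\eta$. In a local holomorphic coordinate $a+ib$, we have $\tilde u_b=J\tilde u_a$ and $\tilde u_a=-J\tilde u_b$, up to errors $O(|\db\tilde u|)$. By Stokes' formula,
\begin{align*}
\int\langle dy,d\tilde u\rangle&=-\sum_i\int dy_i\wedge\tilde u^*\lambda_i+O\Big(\int|dy|\,|\db\tilde u|\Big)\\
&=\sum_i\int y_i\,\tilde u^*d\lambda_i+o\big((NA)^{1/2}\big)E(y)^{1/2}.
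\end{align*}
The last sum is $o(NA)$ by \eqref{near}. Thus \eqref{energy} gives $E(y)=o(NA)$.

For a smooth $2$-form $\varphi$ on $X$,
$$
|v^*\varphi-\tilde u^*\varphi|\le C\big(|y|\,|d\tilde u|^2+|dy|\,|d\tilde u|+|dy|^2\big),
$$
and the integral of the right side is $o(NA)$. Since $\tilde u_*[\Sigma']=Nu_*[\Sigma]$, we conclude that $(NA)^{-1}v_*[\Sigma']\to T$. Each $\Sigma'$ is connected, so these currents are multiples of irreducible curves.
\end{proof}

\begin{corollary}\label{affine}
Let $X$ be $\PP^n$, $\CC^n$ or $(\CC^*)^n$, with $n\ge3$. Every $T\in SPC^1(X)$ is a limit of positive multiples of irreducible algebraic curves. In particular $\overline{\cI^1(X)}=SPC^1(X)$, and the current of every effective tropical curve is approximable.
\end{corollary}

\begin{proof}
Each of these spaces is homogeneous, so by convolution we may assume that $T$ is smooth. For $\PP^n$, Theorem \ref{curves} now applies.

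In the other two cases $X$ is Stein and $H^{2n-2}(X,\RR)=0$. Hence $T=dd^cR$ for a smooth real form $R$. Let $f$ be $\log(1+|z|^2)$ on $\CC^n$, and $\log(1+|z|^2)-\frac1{n+1}\sum\log|z_j|^2$ on $(\CC^*)^n$. It is an exhaustion function, and $dd^cf$ is the Fubini--Study form.

Given $c$, take a smooth convex function $\kappa$ which is constant on $(-\infty,c]$ and has slope $1$ on $[c+1,\infty)$. Take a compactly supported cut-off $\chi$ equal to $1$ on $\{f\le c+2\}$. For large $C$, the form
$$
dd^c(\chi R)+C\,(dd^c\kappa(f))^{n-1}
$$
is closed and positive, extends smoothly to $\PP^n$, and equals $T$ on $\{f<c\}$. Apply Theorem \ref{curves} to it and let $c\to\infty$.
\end{proof}

The toric hypothesis in Theorem \ref{curves} cannot be weakened to rationality.

\begin{proposition}\label{threefold}
For every $n\ge3$, $(\mathrm{HC}^+_1)$ fails on some smooth rational projective variety of dimension $n$.
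\end{proposition}

\begin{proof}
Let $Y\subset\PP^3$ be a smooth quartic of Picard number less than $20$. Let $X$ be the blow-up of $\PP^3$ along a smooth intersection of $Y$ with a quintic. Denote the hyperplane class by $h$ and the exceptional divisor by $E$, and identify $Y$ with its strict transform $\iota:Y\to X$. The class $D=5h-E=Y+h$ is trivial on $Y$. The class $D+h$ is ample, because the centre of the blow-up is cut out by quintics.

Take a closed real $(1,1)$-form $\eta$ on $Y$ whose class is non-zero and orthogonal to the N\'eron--Severi group. For small $\varepsilon>0$, the form $\kappa=\omega_{FS}|_Y+\varepsilon\eta$ is K\"ahler. Since $h$ and $E$ span $H^2(X,\RR)$, the current $T=\iota_*\kappa\in SPC^1(X)$ has the class of a hyperplane section of $Y$.

Suppose that effective cycles $Z_k$ converge to $T$. Write $Z_k=Z_k'+Z_k''$, where $Z_k'$ collects the components contained in $Y$. As $Y\cdot Z_k''\ge0$,
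$$
(D+h)\cdot Z_k''\le2D\cdot Z_k''=2D\cdot Z_k\to2D\cdot\{T\}=0 .
$$
Hence $Z''_k\to0$, and $Z_k'\to\kappa$ as currents on $Y$. The class of $\kappa$ then lies in the real span of the N\'eron--Severi group, a contradiction. For $n>3$, take $T\times\{\text{point}\}$ in $X\times\PP^{n-3}$, and push any approximation forward to $X$.
\end{proof}

We leave the following questions open.

\begin{problem}
The current of Proposition \ref{threefold} is carried by a surface. Does $(\mathrm{HC}^+_1)$ hold on every projective manifold for currents with no mass on proper subvarieties?
\end{problem}

\begin{problem}
For $2\le p\le n-2$, which effective tropical cycles $V$ satisfy $\TT(V)\in\cA^p((\CC^*)^n)$?
\end{problem}

\end{document}
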